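# Predictive matching and the admissibility of confidence sets in normal linear models

Claude

*Autonomous unpublished manuscript*

**Abstract.** Student's interval and the $F$ ellipsoid are the standard confidence sets for $p$ regression coefficients when the error variance is unknown. We show that they are admissible, in terms of coverage probability and expected volume, if and only if $p\le2$. This holds for every sample size, every level and any number of other coefficients. The main tool is predictive matching, a criterion from objective Bayesian model selection. Coverage and volume are weighted by two different priors, linked by a $g$-prior so that both give the least squares estimator the same predictive distribution. The argument also identifies exactly how tight a bound on the variance must be before Student's interval can be improved.

## 1. Introduction

### 1.1. Background

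A basic question about a confidence set is whether some competitor has, at every parameter value, at least the same coverage probability and at most the same expected volume. For a $p$-dimensional normal mean with known variance, the question was studied by Stein (1962) and answered soon afterwards. The usual set is admissible for $p\le2$ [Joshi (1969)] and inadmissible for $p\ge3$ [Brown (1966), Joshi (1967)]. Hwang and Casella (1982, 1984) showed that, for $p\ge 3$, it is improved by recentering at a positive-part James–Stein estimator.

The case of unknown variance, which is the one met in practice, has been harder. Estimated means carry information about the variance, and this information improves the usual point and interval estimators of the variance [Stein (1964), Cohen (1972)]. One might expect it to shorten Student's interval as well, especially in a regression with many coefficients.

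Kabaila, Giri and Leeb (2010) proved that Student's interval is admissible within a particular class of intervals. The closest earlier result is that of Leeb and Kabaila (2017), who proved admissibility for $p\le2$ when expected volumes are compared *conditionally on the residual sum of squares*. That comparison excludes competitors that are longer for some values of the residual sum of squares and shorter for others.

For $p\ge3$, recentered sets are supported by numerical and asymptotic evidence [Chen and Hwang (1988), Hwang and Ullah (1994)], and by exact results for certain nonnormal distributions [Robert and Casella (1990)]; see Casella and Hwang (2012) for a review. To our knowledge, neither admissibility for $p\le2$ under ordinary expected volume, nor finite-sample domination for $p\ge3$ in the normal model, has been established.

We settle both questions, starting from an idea developed for another purpose. Bayarri, Berger, Forte and García-Donato (2012) determine model selection priors by requiring that a minimal sample be unable to discriminate between the models. We impose this requirement on two priors for the *same* model, one weighting coverage and the other weighting volume. It removes the influence of the estimated means on the assessment of the variance, and leaves a problem that is essentially one of location.

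The criteria are given in Section 2 and applied in Section 3. Section 4 collects the conclusions in the notation of regression. The longer proofs are in the Appendix.

### 1.2. Notation

Let $\mathbf y\sim N_n(\mathbf X\boldsymbol\beta,\sigma^2\mathbf I)$, where $\mathbf X$ has full column rank $k$ and $m=n-k\ge1$. The quantity of interest is $\mathbf H\boldsymbol\beta$, where $\mathbf H$ is $p\times k$ of rank $p$. Put $q=k-p$.

After an invertible linear change from $\boldsymbol\beta$ to $(\mu,\eta)$, the least squares estimator $(x,z)$ and the residual sum of squares $s$ are independent, with

$$
x\sim N_p(\mu,\sigma^2\mathbf I),\qquad z\sim N_q(\eta,\sigma^2\mathbf I),\qquad s\sim\sigma^2\chi^2_m . \tag{1}
$$

Here $\mu$ is an invertible linear function of $\mathbf H\boldsymbol\beta$, so the change multiplies all volumes by one constant. Write $\theta=(\mu,\eta,\sigma)$. The standard normal density on $\mathbb R^d$ is $\mathcal N_d$, with $\mathcal N_0=1$, and the $\chi^2_m$ density is $f_m$.

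A *confidence procedure* is a Borel function $\phi(\mathbf y,t)\in[0,1]$, the probability of including $t\in\mathbb R^p$ when $\mathbf y$ is observed. Its coverage probability and expected volume are

$$
C_\phi(\theta)=E_\theta\,\phi(\mathbf y,\mu),\qquad V_\phi(\theta)=E_\theta\int\phi(\mathbf y,t)\,dt .
$$

The standard procedure of level $1-\alpha\in(0,1)$ is

$$
\phi_0(\mathbf y,t)=1\{|x-t|^2<cs\},\qquad c=\frac pm F_{p,m;1-\alpha}. \tag{2}
$$

It suffices to consider procedures that depend on $\mathbf y$ through $(x,z,s)$. The direction of the residual vector is uniform and independent of these statistics, so averaging over it preserves $C_\phi$ and $V_\phi$. If the average equals $\phi_0$ almost everywhere, then so does $\phi$, because $\phi_0$ takes only the values 0 and 1.

## 2. Criteria for comparing confidence sets

### 2.1. Basic criteria

A competitor to $\phi_0$ is asked to meet two requirements.

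**Criterion 1 (Coverage).** $C_\phi(\theta)\ge1-\alpha$.

**Criterion 2 (Expected volume).** $V_\phi(\theta)\le V_{\phi_0}(\theta)$.

Adding a fixed point to a confidence set raises the coverage at that point and costs no volume. As in Joshi (1969), we therefore identify procedures that agree for Lebesgue almost every $(\mathbf y,t)$.

**Definition 1.** The procedure $\phi_0$ is *admissible* on a parameter set if every $\phi$ satisfying Criteria 1 and 2 throughout that set equals $\phi_0$ almost everywhere. When no set is named, the full parameter space is meant.

### 2.2. Predictive matching criterion

To prove admissibility, one may integrate Criterion 1 against a measure $\Pi_C$ and Criterion 2 against a measure $\Pi_V$. Nothing requires these measures to be equal. Separate weights for coverage and length also appear in Kabaila, Giri and Leeb (2010). The difficulty is to choose them well.

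The statistic $(x,z)$ amounts to $k$ observations on $k$ coefficients, with no degrees of freedom left over. It is thus a minimal sample in the sense of Bayarri et al. (2012), which suggests the following requirement.

**Criterion 3 (Predictive matching).** The predictive distribution of $(x,z)$ should be the same under $\Pi_C$ and $\Pi_V$.

Result 3 of Bayarri et al. (2012) indicates how to meet it. On a minimal sample, the $g$-prior of Zellner (1986) multiplies the sampling covariance by $1+g$, and the right-Haar prior $d\sigma/\sigma$ absorbs that factor. We use this identity before integration over $\sigma$.

**Example.** Under one prior, let $\boldsymbol\beta=\boldsymbol\beta_0$ and $\sigma^2=1$. Under another, let

$$
\sigma^2=\frac1{1+g},\qquad \boldsymbol\beta\sim N_k\bigl(\boldsymbol\beta_0,\;g\sigma^2(\mathbf X^t\mathbf X)^{-1}\bigr).
$$

In both cases the least squares estimator is $N_k(\boldsymbol\beta_0,(\mathbf X^t\mathbf X)^{-1})$. The Bayes factor of the second prior to the first is $(1+g)^{m/2}e^{-gs/2}$, a function of the residuals alone.

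This exchange of error variance for prior variance has antecedents in the work of Lehmann and Stein (1948) and Kiefer and Schwartz (1965) on tests. For confidence sets, a single $\Pi_V$ must serve for all hypothesized values of $\mu$ at once.

## 3. Admissibility of the standard confidence set

### 3.1. Proposed priors

Let $h$ be a positive integrable function on $\mathbb R^p$, and put $M=h*\mathcal N_p$. We define two finite measures.

- Under $\Pi_C$, we have $\sigma^2=1$ and $\eta=0$, and $\mu$ has density $h$.
- Under $\Pi_V$, we have $\sigma^2=1/(1+c)$, and $(\mu,\eta)$ is distributed as under $\Pi_C$, convolved with $N_k(0,c\sigma^2\mathbf I)$.

The second is a location mixture of $g$-priors in which *$g$ equals the critical value $c$* of (2). As in the Example, Criterion 3 holds. The predictive densities of $(x,z,s)$ under $\Pi_C$ and $\Pi_V$ are, respectively,

$$
M(x)\mathcal N_q(z)f_m(s)\qquad\text{and}\qquad M(x)\mathcal N_q(z)f_m(s)\,(1+c)^{m/2}e^{-cs/2}. \tag{3}
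$$

Define

$$
D(x,z,s,\mu)=\mathcal N_q(z)f_m(s)\bigl[h(\mu)\mathcal N_p(x-\mu)-M(x)\mathcal N_p(0)e^{-cs/2}\bigr], \tag{4}
$$

and let $D^*=(2\phi_0-1)D$, with positive and negative parts $D^*_+$ and $D^*_-$. Unmarked integrals are with respect to Lebesgue measure in $(x,z,s,\mu)$.

**Proposition 1.** *Suppose that $\phi$ satisfies Criterion 1 whenever $\eta=0$ and $\sigma^2=1$, and Criterion 2 whenever $\sigma^2=1/(1+c)$. Then*

$$
\int|\phi-\phi_0|\,D^*_+\;\le\;\mathcal R(h):=\int D^*_- . \tag{5}
$$

*Proof.* Let $\lambda=\mathcal N_p(0)(1+c)^{-m/2}$. Both measures are finite, and $V_\phi$ is bounded on the support of $\Pi_V$. By (3) and Tonelli's theorem, $\phi D$ is integrable and

$$
\int C_\phi\,d\Pi_C-\lambda\int V_\phi\,d\Pi_V=\int\phi D .
$$

The same holds for $\phi_0$, so the two criteria give $\int(\phi-\phi_0)D\ge0$. Now $(\phi-\phi_0)D=-|\phi-\phi_0|D^*$. Therefore

$$
\int|\phi-\phi_0|D^*_+\le\int|\phi-\phi_0|D^*_-\le\mathcal R(h).\qquad\square
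$$

If we could take $h\equiv1$, then $M\equiv1$, and $D$ would be positive exactly when $|x-\mu|^2<cs$. The right side of (5) would vanish. Since $h$ must be integrable, we approximate the constant by

$$
h_{\varepsilon,b}(\mu)=(1+|\mu|^2)^{-\varepsilon}(1+b^2|\mu|^2)^{-1},\qquad 0<\varepsilon,b\le1. \tag{6}
$$

These are scale mixtures of normal densities with polynomial tails, and they are integrable for $p\le2$. The approximation follows the method of Blyth (1951), with a gradient bound in the spirit of Brown and Hwang (1982).

**Lemma 1.** *If $p\le2$, then $\lim_{\varepsilon\to0}\limsup_{b\to0}\mathcal R(h_{\varepsilon,b})=0$.*

*Proof.* See Appendix A.1. $\square$

### 3.2. One or two coefficients

The main result is stronger than admissibility, since each criterion is needed at only one value of $\sigma$.

**Result 1.** *Let $p\le2$, and fix any $\sigma_0>0$ and $\eta_0\in\mathbb R^q$. Suppose that*

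1. *Criterion 1 holds for all $\mu$ when $\eta=\eta_0$ and $\sigma=\sigma_0$;*
2. *Criterion 2 holds for all $(\mu,\eta)$ when $\sigma=\sigma_0/\sqrt{1+c}$.*

*Then $\phi=\phi_0$ almost everywhere. In particular, $\phi_0$ is admissible.*

*Proof.* Translating $z$ and changing the unit of measurement preserve $\phi_0$, so assume that $\eta_0=0$ and $\sigma_0=1$.

By Lemma 1, there are $\varepsilon_j\to0$ and $b_j\to0$ such that $h_j=h_{\varepsilon_j,b_j}$ satisfies $\mathcal R(h_j)\to0$. We have $0<h_j\le1$ and $h_j\to1$ pointwise. Hence $h_j*\mathcal N_p\to1$ pointwise, and the corresponding functions $D_j^*$ converge to

$$
D^*_\infty=\mathcal N_q(z)f_m(s)\mathcal N_p(0)\,\bigl|e^{-|x-\mu|^2/2}-e^{-cs/2}\bigr| .
$$

Fatou's lemma and (5) give $\int|\phi-\phi_0|D^*_\infty=0$. Since $D^*_\infty>0$ almost everywhere, the result follows. $\square$

A conditional bound on expected volume implies the unconditional one, so Result 1 includes admissibility under the conditional comparison. The number $q$ of other coefficients plays no role, because predictive matching reduces their contribution to the common factor $\mathcal N_q(z)$ in (4).

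### 3.3. Bounds on the variance

The ratio $1+c$ in Result 1 arose from the choice $g=c$. It is the exact threshold.

**Result 2.** *Let $p\le2$, and suppose it is known that $\sigma_1\le\sigma\le\sigma_2$, where $0<\sigma_1\le\sigma_2<\infty$. Then $\phi_0$ is admissible on this parameter set if and only if*

$$
\sigma_2^2/\sigma_1^2\ge1+c. \tag{7}
$$

*If (7) fails, some ball centered at $x$ has strictly greater coverage and strictly smaller expected volume throughout the set.*

*Proof.* See Appendix A.2. $\square$

The improvement below the threshold enlarges the ball when $s$ is small and reduces it when $s$ is large. This is the kind of exchange that a comparison conditional on $s$ does not permit.

### 3.4. Three or more coefficients

For $p\ge3$ and $a\ge0$, consider

$$
\phi_a(\mathbf y,t)=1\{|\delta_a-t|^2<cs\},\qquad \delta_a=\Bigl(1-\frac{as}{|x|^2}\Bigr)_+x. \tag{8}
$$

This set has the same volume as $\phi_0$ for every sample.

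Put $\nu=m+p+2$, and let $s^*$ be the solution of

$$
3s^*\Pr(\chi^2_\nu\le s^*/4)=2^{2p-1}(p+1)(1+4c)^{\nu/2}\,E(\chi^2_\nu-s^*)_+ . \tag{9}
$$

The solution exists and is unique, since the left side increases continuously from 0 to $\infty$ while the right side decreases continuously to 0. Let $a^*>0$ be the largest $a\le c$ for which

$$
a+\sqrt{ac}\le(p-2)/s^* . \tag{10}
$$

**Result 3.** *Let $p\ge3$. For every $\theta$, the coverage $C_{\phi_a}(\theta)$ is strictly increasing in $a\in[0,a^*]$. In particular, if $0<a\le a^*$, then $C_{\phi_a}(\theta)>1-\alpha$ for all $\theta$.*

*Proof.* See Appendix A.3. $\square$

The proof uses the polar representation of coverage from Hwang and Casella (1982, 1984). Their known-variance theorem cannot simply be applied given $s$, because the effective shrinkage constant $as$ is unbounded. We show that the possible loss at large $s$ is outweighed by the gain at small $s$, uniformly in $\mu$. The value $a^*$ is conservative, and we do not prove domination at the customary constant $(p-2)/(m+2)$.

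Results 1 and 3 together give the complete answer.

**Corollary 1.** *For every $m\ge1$, $q\ge0$ and $\alpha\in(0,1)$, the standard confidence set is admissible if and only if $p\le2$.*

## 4. Methodological summary for linear models

The standard set for $\mathbf H\boldsymbol\beta$ consists of the points $t$ with

$$
(\mathbf H\hat{\boldsymbol\beta}-t)^t\bigl[\mathbf H(\mathbf X^t\mathbf X)^{-1}\mathbf H^t\bigr]^{-1}(\mathbf H\hat{\boldsymbol\beta}-t)<c\,\mathrm{SSE}.
$$

For one or two coefficients it cannot be uniformly improved. Consider any essentially different procedure with guaranteed coverage, whether obtained by variable selection, model averaging or shrinkage. By Result 1, for *every* $\sigma$ there is a $\boldsymbol\beta$ at which that procedure has larger expected volume.

Bounds on $\sigma$ change this conclusion only when their ratio is below $\sqrt{1+c}$. For a 95% Student interval with nine degrees of freedom, this threshold is about $1.25$.

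For three or more coefficients, recentering as in (8), with $0<a\le a^*$, raises the coverage at every parameter value without changing the volume.

## Appendix

### A.1. Proof of Lemma 1

Write $h=h_{\varepsilon,b}$. The letter $K$ denotes finite positive constants depending only on $p$, $m$ and $c$.

*Reduction to an integral over $(x,\mu)$.* Put $u=\mu-x$ and $\ell=\log\{h(x+u)/M(x)\}$. The bracket in (4) equals

$$
M(x)\mathcal N_p(0)\bigl(e^{\ell-|u|^2/2}-e^{-cs/2}\bigr).
$$

Thus $D>0$ exactly when $cs>|u|^2-2\ell$, whereas $\phi_0=1$ exactly when $cs>|u|^2$. It follows that $D^*<0$ only if $cs$ lies between these two numbers. In that case $e^{-cs/2}$ lies between $e^{-|u|^2/2}$ and $e^{\ell-|u|^2/2}$, so the bracket has absolute value at most $\mathcal N_p(u)|h(x+u)-M(x)|$. Integration over $z$ and $s$ gives

$$
\mathcal R(h)\le\iint\mathcal N_p(u)\,|h(x+u)-M(x)|\,\Pr\bigl(\bigl|c\chi^2_m-|u|^2\bigr|\le2|\ell|\bigr)\,du\,dx. \tag{11}
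$$

Since $m\ge1$, the density of $c\chi^2_m$ at $v>0$ is at most $Kv^{-1/2}$. For $r,d>0$, therefore,

$$
\Pr(|c\chi^2_m-r|\le d)\le K\bigl(\sqrt{r+d}-\sqrt{(r-d)_+}\bigr)\le K\min\{\sqrt d,\;d/\sqrt r\}.
$$

Use the first bound in the minimum when $p=1$, and the second when $p=2$. In both cases, the probability in (11) is at most

$$
K|\ell|^{p/2}|u|^{1-p}. \tag{12}
$$

*Variation of the prior.* Write $\langle x\rangle=(1+|x|^2)^{1/2}$, and set

$$
\psi(x)=\frac{\varepsilon}{\langle x\rangle}+\frac b{\langle bx\rangle},\qquad A=1+|u|.
$$

Then $|\nabla\log h|\le2\psi$. The functions $\langle x\rangle$ and $\langle bx\rangle$ are 1-Lipschitz and at least 1. Each therefore changes by a factor between $A^{-1}$ and $A$ along the segment from $x$ to $x+u$. Consequently,

$$
A^{-4}\le\frac{h(x+u)}{h(x)}\le A^4,\qquad\Bigl|\log\frac{h(x+u)}{h(x)}\Bigr|\le2A^2\psi(x),
$$

and hence $|h(x+u)-h(x)|\le2A^6h(x)\psi(x)$.

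Integrating against $\mathcal N_p(u)$ shows that $M\ge h/K$ and $|M-h|\le Kh\psi$. These imply $|\log(M/h)|\le K\psi$. We conclude that

$$
|h(x+u)-M(x)|\le KA^6h(x)\psi(x),\qquad|\ell|\le KA^2\psi(x). \tag{13}
$$

*Passage to the limit.* The function $\mathcal N_p(u)A^{6+p}|u|^{1-p}$ is integrable on $\mathbb R^p$. With $\gamma=1+p/2$, (11)–(13) yield

$$
\mathcal R(h)\le K\int h\psi^\gamma\,dx\le K\varepsilon^\gamma\int\langle x\rangle^{-\gamma-2\varepsilon}dx+Kb^{1-p/2}\int\langle v/b\rangle^{-2\varepsilon}\langle v\rangle^{-2-\gamma}\,dv,
$$

where $v=bx$ in the last integral. For fixed $\varepsilon$, the second term tends to 0 as $b\to0$, by dominated convergence and because $p\le2$.

When $p=1$, the first term is at most $K\varepsilon^{3/2}$. When $p=2$, its integral equals $\pi/\varepsilon$, so the term is at most $K\varepsilon$. This proves the lemma. $\square$

### A.2. Proof of Result 2

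If (7) holds, apply Result 1 with $\sigma_0=\sigma_2$.

Otherwise, choose $v$ with $\sigma_2^2/(1+c)<v<\sigma_1^2$, and let $s_1$ be $v$ times the median of $\chi^2_{m+p}$. For $|\varepsilon|\le1/2$, consider the ball

$$
|x-t|^2<cs\{1+\varepsilon\operatorname{sgn}(s_1-s)\}.
$$

Let $W\sim\chi^2_m$, let $G_p$ be the $\chi^2_p$ distribution function, and put $S=\operatorname{sgn}(s_1-\sigma^2W)$. The coverage of the ball is $E\,G_p(cW(1+\varepsilon S))$. Its expected volume is a constant multiple of $\sigma^pE[W^{p/2}(1+\varepsilon S)^{p/2}]$. Neither depends on $(\mu,\eta)$.

The function $wf_p(cw)f_m(w)$ is proportional to the density of $\chi^2_{m+p}/(1+c)$. The derivative of the coverage at $\varepsilon=0$ is therefore a positive multiple of

$$
2\Pr\{\chi^2_{m+p}<(1+c)s_1/\sigma^2\}-1 .
$$

Similarly, $w^{p/2}f_m(w)$ is proportional to $f_{m+p}(w)$, so the derivative of the expected volume is a positive multiple of

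$$
2\Pr\{\chi^2_{m+p}<s_1/\sigma^2\}-1 .
$$

By the choice of $v$, the first expression is positive and the second negative for every $\sigma\in[\sigma_1,\sigma_2]$.

Both derivatives are jointly continuous in $(\varepsilon,\sigma)$, by dominated convergence. By compactness, they keep their signs on $[0,\varepsilon_0]\times[\sigma_1,\sigma_2]$ for some $\varepsilon_0>0$. The ball with $\varepsilon=\varepsilon_0$ has the stated properties. $\square$

### A.3. Proof of Result 3

By scale equivariance, take $\sigma=1$. Condition on $s$, and put

$$
w=x/\sqrt s,\qquad\zeta=\mu/\sqrt s,\qquad t=|\zeta|.
$$

Then $w\sim N_p(\zeta,\mathbf I/s)$. Coverage occurs when $(1-a/|w|^2)_+w$ belongs to the open ball $B$ with center $\zeta$ and radius $\sqrt c$. Denote the conditional probability of this event by $P(a,s)$.

The shrinkage map preserves rays from the origin. It takes the value of norm $\rho>0$ on a ray at the point of norm

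$$
R(\rho,a)=\tfrac12\bigl(\rho+\sqrt{\rho^2+4a}\bigr).
$$

We will use the elementary relations

$$
R-\rho=\frac aR,\qquad\max\{\rho,\sqrt a\}\le R\le\rho+\sqrt a,\qquad\frac{\partial R}{\partial a}=\frac R{R^2+a},\qquad\frac12\le\frac{\partial R}{\partial\rho}\le1. \tag{14}
$$

*The case $t<\sqrt c$.* Here $B$ contains the origin. On each ray it consists of the points of norm less than some $\rho_+$, and coverage occurs when $|w|<R(\rho_+,a)$. Thus $P(a,s)$ is strictly increasing in $a$.

This case corresponds to $s>|\mu|^2/c$, which has positive probability. It therefore suffices to show, for $\mu\ne0$, that

$$
Q(a)=\int_0^{|\mu|^2/c}P(a,s)f_m(s)\,ds
$$

is nondecreasing on $[0,a^*]$. From now on, $t>\sqrt c$ and $0<a\le a^*\le c$.

*The derivative in $a$.* A ray at angle $\omega$ to $\zeta$ meets $B$ when $\omega<\omega_0=\arcsin(\sqrt c/t)$. Define $\gamma\in[0,\pi/2)$ by $t\sin\omega=\sqrt c\sin\gamma$. The ray meets $B$ at the norms between $\rho_-$ and $\rho_+$, where

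$$
\rho_\pm=\kappa\pm d,\qquad\kappa=t\cos\omega,\qquad d=\sqrt c\cos\gamma .
$$

With $R_\pm=R(\rho_\pm,a)$, polar coordinates give

$$
P(a,s)=A_ps^{p/2}\int_0^{\omega_0}\sin^{p-2}\omega\int_{R_-}^{R_+}r^{p-1}e^{-s(r^2-2\kappa r+t^2)/2}\,dr\,d\omega,
$$

where $A_p>0$ depends only on $p$. Since $\rho_-\ge t-\sqrt c>0$, this function is continuously differentiable in $a\ge0$, and

$$
\frac{\partial P}{\partial a}=A_ps^{p/2}\int_0^{\omega_0}(J_+-J_-)\sin^{p-2}\omega\,d\omega,
$$

where

$$
J_\pm=\frac{R_\pm^p}{R_\pm^2+a}\,e^{-s\Delta_\pm/2},\qquad\Delta_\pm=R_\pm^2-2\kappa R_\pm+t^2 .
$$

Let $L=\log(R_+/R_-)$. Using $2\kappa=\rho_++\rho_-$ and (14), we obtain

$$
\Delta_+-\Delta_-=(R_+-R_-)\Bigl(\frac a{R_+}+\frac a{R_-}\Bigr)=2a\sinh L .
$$

Because $R^2/(R^2+a)$ increases with $R$, it follows that

$$
J_+/J_-\ge\exp\{(p-2)L-sa\sinh L\}.
$$

By (14), $d\le R_+-R_-\le2d$ and $R_-\ge\sqrt a$. Hence $e^L\le1+2\sqrt{c/a}$, and

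$$
a\sinh L\le aL\cosh L\le aL\,\frac{1+e^L}2\le\varepsilon L,\qquad\text{where }\varepsilon=a+\sqrt{ac}.
$$

Put $s_0=(p-2)/\varepsilon$, so that $s_0\ge s^*$ by (10). The inequality $e^v-1\ge v$ gives $J_+-J_-\ge\varepsilon(s_0-s)LJ_-$. Changing variables from $\omega$ to $\gamma$ then yields

$$
\frac{\partial P}{\partial a}\ge A_p\,\varepsilon(s_0-s)s^{p/2}\,U, \tag{15}
$$

where

$$
U=\frac{c^{(p-1)/2}}{t^{p-2}}\int_0^{\pi/2}\frac{\cos\gamma}\kappa\,LJ_-\sin^{p-2}\gamma\,d\gamma\;\ge0 .
$$

*An upper bound for $U$.* We have $\kappa^2=t^2-c\sin^2\gamma\ge t^2\cos^2\gamma$. Also $R_-\le2t$, $L\le2d/R_-$ and $J_-\le R_-^{p-2}$. Since $p\ge3$, these give $LJ_-\le2d(2t)^{p-3}$, and therefore

$$
U\le\frac{B_0}{t^2},\qquad B_0=\frac{2^{p-2}c^{p/2}}{p-1}. \tag{16}
$$

*A lower bound for $U$ when $t\ge2\sqrt c$.* Now $\kappa\le t$, $R_-\ge t/2\ge\sqrt a$ and $R_+\le2t$. In particular,

$$
L\ge(R_+-R_-)/R_+\ge d/(2t).
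$$

The point of norm $R_-$ on the ray is within $\sqrt a\le\sqrt c$ of the boundary of $B$. Its squared distance $\Delta_-$ from $\zeta$ is thus at most $4c$, so

$$
J_-\ge\tfrac12(t/2)^{p-2}e^{-2cs}.
$$

Finally,

$$
\int_0^{\pi/2}\sin^{p-2}\gamma\cos^2\gamma\,d\gamma\ge\int_0^{\pi/2}\sin^{p-2}\gamma\cos^3\gamma\,d\gamma=\frac2{(p-1)(p+1)} .
$$

Combining these bounds gives

$$
U\ge\frac{B_0\,e^{-2cs}}{2^{2p-3}(p+1)\,t^2}. \tag{17}
$$

*Integration over $s$.* Let $I(a)$ be the integral of the right side of (15) against $f_m(s)\,ds$ over $0<s<|\mu|^2/c$. By (16), that right side is bounded uniformly in $a\in(0,a^*]$ and in this range of $s$. Fubini's theorem gives

$$
Q(a_2)-Q(a_1)\ge\int_{a_1}^{a_2}I(a)\,da,\qquad0\le a_1<a_2\le a^* .
$$

It remains to show that $I(a)\ge0$. If $|\mu|^2\le cs_0$, the integrand defining $I(a)$ is nonnegative.

Suppose instead that $|\mu|^2>cs_0$. Then $s\le s_0/4$ implies $t\ge2\sqrt c$. Apply (17) on $(0,s_0/4]$, discard the nonnegative contribution from $(s_0/4,s_0]$, and apply (16) for $s>s_0$. Since $t^{-2}=s/|\mu|^2$ and $s^{p/2+1}f_m(s)$ is proportional to $f_\nu(s)$, the integral $I(a)$ is at least a positive multiple of

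$$
\frac{3s_0}{2^{2p-1}(p+1)}\int_0^{s_0/4}e^{-2cs}f_\nu(s)\,ds-E(\chi^2_\nu-s_0)_+ . \tag{18}
$$

The integral in (18) equals $(1+4c)^{-\nu/2}\Pr\{\chi^2_\nu\le(1+4c)s_0/4\}$, which is at least $(1+4c)^{-\nu/2}\Pr(\chi^2_\nu\le s_0/4)$. Since $s_0\ge s^*$, equation (9) shows that (18) is nonnegative. This completes the proof. $\square$
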